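\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Logarithmic Separation between Mutation and Lazy Evaluation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}
A purely functional program creates records and follows pointers, but never
changes a record. It can imitate $T$ steps of a program with mutation in
$O(T\log T)$ steps by keeping the memory in a balanced tree.
Pippenger~\cite{Pippenger1997} proved that strict (eagerly evaluated) programs
must sometimes pay this logarithm. His theorem has two restrictions. The
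computation is \emph{on-line}, so each answer is due before the next input is
read. It is also \emph{symbolic}, so the data are indivisible symbols from an
infinite alphabet.

Bird, Jones, and de Moor~\cite{BJM1997} then solved Pippenger's problem in
linear time with a lazy program. Lazy evaluation, as used in Haskell,
overwrites a suspended computation by its value, and this limited form of
mutation is enough to defeat the lower bound. To our knowledge, it has remained
open since 1997 whether lazy programs are ever asymptotically slower than
pointer programs with mutation, and whether either restriction can be removed
from Pippenger's theorem.

Our main question is therefore: Can laziness replace mutation at no asymptotic
cost?

\paragraph{Our results.}
It cannot. We give three problems that are solvable in $O(n)$ time with
mutation. For purely functional programs, strict or lazy, their complexities
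are
\[
\begin{array}{ll}
\text{on-line, symbolic:} & \Theta(n\log n),\\[2pt]
\text{on-line, finite alphabet:} & \Omega\bigl(n\log n/(\log\log n)^2\bigr),\\[2pt]
\text{off-line, symbolic, one output bit:} & \Theta(n\log n).
\end{array}
\]
The first bound determines the worst-case slowdown of lazy evaluation in
Pippenger's setting. The other two each remove one of his restrictions, and
appear to be new even for strict programs. The two symbolic bounds hold for
every pointer machine in which a node can be modified only once, and they allow
equality tests on symbols and on pointers.

Over a finite alphabet, a factor $(\log\log n)^2$ remains between our bound and
the general simulation. We also do not remove both restrictions at once. A pure
program simulates a multitape Turing machine with constant overhead, so this
would require a superlinear Turing machine lower bound for an off-line problem
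that pointer machines solve in linear time.

\paragraph{The Snapshot Construction.}
Our construction resembles the one by which Bille et al.~\cite{Bille2026} separate LZ77
from LZ-End and grammars. They write fresh symbols into an array in bit-reversal
order and consider all snapshots of the array. A phrase containing a fresh
symbol cannot be copied from before the update that wrote it. This forces new
phrases at every level of a binary tree over the array, and these are counted by
means of lowest common ancestors and disjoint time intervals. A grammar is an
immutable pointer structure, which suggests seeking a similar bound for the heap of
a functional program.

We store data in the nodes of a binary tree, which we call cells. Each round
overwrites one root-to-leaf path, in bit-reversal order, so level $j$ is renewed
every $2^j$ rounds. The round then queries one cell on each of
$h=\Theta(\log n)$ levels. With mutation, every possible query has a precomputed
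list of pointers to its cells, and a round takes $O(h)$ time.

Suppose that a functional program answers a query in $o(h^2)$ time. Then two of
the reported symbols are close to their lowest common ancestor in the part of
the heap that it explores, and we charge the query to this ancestor. Even under
lazy evaluation, a heap node is close to only a few symbols during the entire
computation. Each of these symbols is current only for a limited interval of
rounds. Hence a heap of near-linear size serves only a vanishing fraction of the
possible queries.

Bits, unlike symbols, can be stored in encoded form. Here the different renewal
rates become essential. We assign to level $j$ the heap nodes of age roughly
$2^j$, so a fast query visits few nodes assigned to a typical level. An encoding
argument shows that most cells then have a small set of nodes that such queries
cannot avoid. These nodes take the place of the symbols in the charging
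argument.

For the off-line bound, we let each query depend on equality tests on the
symbols fetched by the previous query. An adversary can then force the program
to process most rounds one at a time.

\subsection*{Related work}
The snapshots of Bille et al.~\cite{Bille2026} are close to the bit-reversal
strings of Shibata and Fujie~\cite{SF2026}. Earlier lower bounds based on bit
reversal include those of Wilber~\cite{Wilber1989} and of P\u{a}tra\c{s}cu and
Demaine~\cite{PD2006}. The charging in~\cite{Bille2026} uses that a phrase covers
an interval of the array, whereas a heap node can combine arbitrary cells. We
instead count pairs of items with a nearby common ancestor.
This is the technique of Chazelle~\cite{Chazelle1990} and of Chazelle and
Rosenberg~\cite{CR1996} for static range reporting on pointer machines.

Pippenger's problem~\cite{Pippenger1997} applies one fixed permutation to many
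successive tuples, and his proof counts the control paths of a strict program.
The lazy solution~\cite{BJM1997} permutes a tuple of streams once and advances
every stream in every round. In our construction, a cell is overwritten many
times between two typical uses of a stored pointer to it, so advancing streams
is too expensive. Ben-Amram~\cite{BenAmram1996} discusses Pippenger's
assumptions, and Okasaki~\cite{Okasaki1998} gives many data structures in which
laziness does replace mutation. Ben-Amram and Galil~\cite{BG1992} prove a
logarithmic separation between random access machines and pointer machines for
incompressible data. Our linear-time programs use neither arrays nor address
arithmetic.

Our proof for binary data borrows three further ideas. Grouping memory by age is
the chronogram method of Fredman and Saks~\cite{FS1989}. Decoding from a random
sample of memory is cell sampling~\cite{PTW2010}, which Larsen~\cite{Larsen2012}
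combined with the chronogram. The use of many disjoint probe sets, or else a
small hitting set, follows the lower bound of Katz and Trevisan~\cite{KT2000}
for locally decodable codes.

\paragraph{AI Declaration}
The results and the text of this paper were produced by Claude, an AI system
made by Anthropic. The proofs have not been checked by a human or by a proof
assistant.

\paragraph{Organization.}
Section~\ref{sec:definitions} describes the machines and the on-line problem.
Section~\ref{sec:results} states the three theorems and transfers them to
functional programs. Section~\ref{sec:growing} presents the snapshots, the
charging lemma, and the symbolic on-line bound. Section~\ref{sec:binary} treats
binary data, and Section~\ref{sec:offline} treats off-line computation.

\section{Definitions}
\label{sec:definitions}

We write $\log$ for $\log_2$. Constants in asymptotic notation may depend on the
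machine under discussion.

\paragraph{Pointer machines.}
A \emph{record} consists of a tag from a finite set and a bounded number of
pointers to nodes. A \emph{node} has a \emph{body}, which is a record fixed at
allocation, and a \emph{slot}, which starts empty and may later hold a record.
The nodes form the \emph{heap} and are never deleted.

A machine is deterministic and has a finite control and finitely many pointer
registers. In one step it inspects the nodes in its registers. It sees their
tags, which of their slots are empty, and which registers are equal. Based on
this and on its state, it may allocate a bounded number of nodes, store a record
in the slot of an inspected node, reload its registers, change state, and emit
an answer. Every pointer that it stores or loads is taken from a register or an
inspected node, or points to a node allocated in this step.

A \emph{mutable} machine may overwrite a full slot. Up to constant factors, this
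is impure Lisp. A \emph{write-once} machine may only fill empty slots. For a
given machine, let $d\ge2$ be a constant that bounds the number of registers,
the number of pointers in a node, and the number of nodes allocated or changed
in a step. The heap is a directed graph of out-degree at most $d$. On a
write-once machine, this graph never loses an edge.

\paragraph{Input and output.}
Symbolic data arrive as \emph{atoms}. Each occurrence of a symbol in the input
has its own atom, which is a node without pointers or slot. The symbols come
from an infinite alphabet. A step sees which atoms in its registers carry equal
symbols, and it may emit one of these atoms. The machine learns nothing else
about the symbols and cannot create atoms.

An \emph{off-line} machine starts with its input as a linked list in the heap.
For an \emph{on-line} machine, the list is revealed gradually. A dedicated
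register holds the last \emph{input node}, whose slot is empty. A \emph{read
step} fills this slot with the next input item and a pointer to a new last input
node. No other step writes the slot of an input node. The machine must emit its
$i$th answer before reading item $i+1$. In both cases, the running time is the
worst-case number of steps up to the last answer on inputs of length $n$.

\paragraph{Pure machines.}
An on-line write-once machine is \emph{pure} if its slots serve only as a cache,
in the following sense. Stop a run just before a read step, empty the slots of
any set of nodes other than input nodes, and resume. We require that, for every
$i$, the $i$th answer is the same as in the undisturbed run if it is emitted at
all.

\paragraph{The pointer problem.}
The input is a sequence of commands acting on objects and on four cursors. An
object has two links, numbered $0$ and $1$, and a datum. A new object links to
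itself and holds the constant $0$. Initially all cursors are at one new object.
For cursors $a,b$ and $f\in\{0,1\}$, the commands are
\[
a\gets\mathtt{new},\quad a\gets b,\quad a\gets b.f,\quad a.f\gets b,\quad
\mathtt{write}(a,\sigma),\quad \mathtt{print}(a).
\]
The command $\mathtt{write}(a,\sigma)$ sets the datum at $a$ to $\sigma$. The
answer to $\mathtt{print}(a)$ is the datum at $a$, and every other command is
answered by a blank. The problem is on-line. Since no answer is determined before
its command is read, reads and answers alternate. In the \emph{symbolic} pointer
problem $\sigma$ is an atom. In the \emph{binary} pointer problem
$\sigma\in\{0,1\}$, so the input and output alphabets are finite. A mutable
machine solves either version in $O(1)$ steps per command by executing the
commands directly.

\section{Results}
\label{sec:results}

We state the three lower bounds for machines first.

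\begin{theorem}\label{thm:symbolic}
Every write-once machine for the symbolic pointer problem has running time
$\Omega(n\log n)$.
\end{theorem}

\begin{theorem}\label{thm:binary}
Every pure machine for the binary pointer problem has running time
$\Omega\bigl(n\log n/(\log\log n)^2\bigr)$.
\end{theorem}

\begin{theorem}\label{thm:offline}
There is a decision problem on lists of $n$ atoms that a mutable machine solves
in $O(n)$ steps, and for which every off-line write-once machine has running
time $\Omega(n\log n)$.
\end{theorem}

\subsection{Consequence for Functional Programs}

A strict program keeps its records and its call stack in node bodies and fills
no slots itself. It is therefore a write-once machine, and a pure one in the
on-line setting.

For lazy programs we count the steps of the standard call-by-need evaluator
\cite{Launchbury1993,Sestoft1997}, which we now recall. Expressions are
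variables, abstractions, applications to a variable, constructors applied to
variables, recursive \texttt{let} expressions, and \texttt{case} expressions.
Abstractions and constructor applications are \emph{values}. A program is an
expression whose one free variable is the input list. We represent a list over a
finite alphabet with one constructor per letter, having the tail as its field.
A \emph{closure} is a subexpression of the program, or such a list cell, together
with a pointer for each free variable. The evaluator has a current closure and a
stack, and it applies the following rules.
\begin{enumerate}[label=(\arabic*),itemsep=2pt]
\item A \texttt{let} allocates one node per binding, with the closure of the
bound expression as its body. Evaluation continues with the inner expression.
\item An application or a \texttt{case} pushes a frame holding the argument or the
alternatives, and continues with the function or the examined expression. A value
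that meets this frame pops it, and evaluation continues with the function body or
the matching alternative.
\item A variable pointing to a node $u$ continues with the value in the slot of
$u$, after a read step if $u$ is the last input node. If $u$ is any other node with
an empty slot, it pushes a \emph{marker} for $u$ and continues with the body of
$u$. A value that meets this marker pops it and is stored in the slot of $u$, if
that slot is still empty.
\item A value that meets the empty stack is a cell of the output list. Its letter
is emitted, and evaluation continues with its tail.
\end{enumerate}
In the symbolic setting, atoms are additional values with a primitive equality
test, and list cells may carry them.

\begin{lemma}[Program-to-machine conversion]\label{lem:conversion}
Every lazy program is executed with constant overhead by a write-once machine.
For an on-line program over a finite alphabet, this machine is pure.
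\end{lemma}
\begin{proof}
The program is fixed, so closures, frames, and markers are records. Keep the
stack as a linked list of node bodies. Each rule then takes $O(1)$ steps, and no
full slot is overwritten.

Purity follows from the usual comparison with call-by-name. Fix the input. The
\emph{unfolding} $\bar c$ of a closure or frame $c$ is the possibly infinite tree
obtained by recursively replacing each pointer by the body of its target, except
that a pointer to the $i$th input node becomes a leaf $i$. Unfoldings do not
depend on slots. Write $\bar u$ for the unfolding of the body of a node $u$.

The \emph{reference evaluator} applies rules (1)--(4) to unfoldings, without
slots or markers. At a variable it continues with the corresponding subtree. If
this subtree is the leaf $i$, it continues with the list cell made of the $i$th
input letter and the leaf $i+1$. This evaluator is deterministic. Write $\to^*$
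for a sequence of its steps that does not use rule~(4). Such a sequence remains
valid when further frames are placed below the stack.

Let $c$ be the current closure of the lazy evaluator. We claim three invariants.
\begin{enumerate}[label=(\alph*),itemsep=2pt]
\item If a non-input node $u$ has the value $v$ in its slot, then
$(\bar u,\emptyset)\to^*(\bar v,\emptyset)$.
\item If $F$ is the sequence of frames above a marker for $u$, with markers
omitted, then $(\bar u,\emptyset)\to^*(\bar c,\bar F)$.
\item If $F$ is the sequence of all frames, then the reference evaluator, started
on the program, reaches $(\bar c,\bar F)$ having emitted the same answers.
\end{enumerate}
Rules (1), (2), and (4), and entering a body or an input node, are each matched by
one reference step. A new marker satisfies (b) trivially, and no marker is present
when rule~(4) applies. Using the slot of a non-input node is matched by one
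reference step followed by the sequence in (a). Popping a marker leaves the
unfolded state unchanged, and (b) gives (a) for the slot being filled. Finally,
emptying slots of non-input nodes preserves all three invariants. By (c), both
the disturbed and the undisturbed run emit the answers of the reference evaluator.
\end{proof}

\begin{corollary}
For strict and for lazy purely functional programs, the symbolic pointer problem
and the problem of Theorem~\ref{thm:offline} have complexity $\Theta(n\log n)$,
and the binary pointer problem requires $\Omega(n\log n/(\log\log n)^2)$ steps.
All three problems take $O(n)$ steps with mutation.
\end{corollary}
\begin{proof}
The lower bounds follow from the three theorems and
Lemma~\ref{lem:conversion}. The upper bounds use the standard
simulation~\cite{Pippenger1997}. Name the nodes of the mutable machine by lists of
$O(\log n)$ bits, and keep their contents in a binary trie updated by path copying.
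A lazy program can enforce the strict evaluation order with \texttt{case}.
\end{proof}

\section{Construction over a Growing Alphabet}
\label{sec:growing}

Let $h$ be a multiple of $32$ that is sufficiently large in terms of $d$, and put
\[
k=2^{2h},\qquad Q=2^{4h},\qquad M=2^{5h},\qquad J=\{h+1,\ldots,2h\}.
\]
Let $\mathcal T$ be a complete binary tree of height $2h$. From now on a
\emph{level} is an element $j\in J$. The \emph{cells} of level $j$ are the $2^j$
vertices of $\mathcal T$ at depth $j$, named by their $j$-bit paths from the root.

\paragraph{Queries.}
Identify the field with $k$ elements with $\{0,1\}^{2h}$, and fix distinct field
elements $\xi_j$ for $j\in J$. A \emph{query} is a pair $q=(\alpha,\beta)$ of field
elements, so there are $Q$ queries. Let $y_j(q)$ be the cell named by the first $j$
bits of $\alpha+\beta\xi_j$. For $j\ne j'$, the map
$q\mapsto(\alpha+\beta\xi_j,\alpha+\beta\xi_{j'})$ is a bijection. Hence cells $y$
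and $y'$ of levels $j$ and $j'$ satisfy
\begin{equation}\label{eq:uniform}
\#\{q:y_j(q)=y\}=Q2^{-j},\qquad
\#\{q:y_j(q)=y,\ y_{j'}(q)=y'\}=Q2^{-j-j'}.
\end{equation}

\paragraph{Setup.}
The input begins by building $\mathcal T$ and a \emph{directory}. The directory is
a complete binary tree with one leaf per query, and the leaf of $q$ heads a list of
$h$ objects linking to the cells $y_j(q)$. Any structure with $N$ objects can be
built with $O(N\log N)$ commands: build an auxiliary balanced tree, use its leaves
as the objects, and set each link by two walks from its root. Here $N=O(hQ)$, so
the setup has $O(M)$ commands. Afterwards two cursors stay at the roots of
$\mathcal T$ and of the directory.

\paragraph{Rounds.}
The setup is followed by rounds $t=1-k,\ldots,M$. Round $t$ starts with an
\emph{update}. It walks down $\mathcal T$ along the bits of $t\bmod k$, least
significant bit first, and writes a datum into each of the $h$ cells it passes.
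The cell written on level $j$ corresponds bijectively to $t\bmod 2^j$. Thus
\begin{equation}\label{eq:renewal}
\text{any $2^j$ consecutive rounds write every cell of level $j$ exactly once.}
\end{equation}
If $t\ge1$, the round continues with a query $q_t$. It walks down the directory to
$q_t$, traverses the list, and prints the $h$ cells $y_j(q_t)$.

The input has $\Theta(hM)$ commands. This number grows by a bounded factor between
consecutive values of $h$, so by padding we may assume
\begin{equation}\label{eq:length}
n=\Theta(hM),\qquad \log n=\Theta(h),\qquad n\log n=\Theta(h^2M).
\end{equation}

\subsection{The Charging Argument}

Consider a sequence of consecutive steps, and let $G$ be the heap at its start. A
node of $G$ is \emph{touched} if it is in a register at the start of one of these
steps. A \emph{search forest} in $G$ is a subgraph consisting of at most $d$
disjoint trees, with edges directed away from their roots.

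\begin{lemma}\label{lem:forest}
The nodes touched in $s$ steps are the nodes of a search forest in $G$, and there
are at most $ds$ of them.
\end{lemma}
\begin{proof}
Take the initial register contents as roots. By induction on the steps, whenever a
pointer to a node of $G$ is loaded or stored, that node is a root or an
out-neighbor in $G$ of a node that has already been touched. Every other touched
node can therefore be given a parent that was touched earlier. Each step touches at
most $d$ nodes.
\end{proof}

A \emph{witness system} in a directed graph assigns a set $K_t(y)$ of nodes to
every round $t\in[1,M]$ and every cell $y$. The members of $K_t(y)$ are the
witnesses of $y$ in round $t$. For every node $u$ and level $j$ we require:
\begin{enumerate}[label=(W\arabic*),leftmargin=3.2em,itemsep=2pt]
\item In each round, $u$ is a witness of at most $2^{h/8}$ cells of level $j$.
\item There are at most $2^{j+1}$ rounds in which $u$ is a witness of some cell of
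level $j$.
\end{enumerate}
Let $\varepsilon=1/(1024\log d)$. A pair $(t,q)$ is \emph{cheap} in the graph if
some search forest with at most $\varepsilon h^2$ nodes meets $K_t(y_j(q))$ for at
least $h/32$ levels $j$. Adding nodes, edges, or witnesses keeps a cheap pair cheap.

\begin{lemma}\label{lem:charging}
Let $G$ have out-degree at most $d$ and at most $2^{h/8}M$ nodes. For every witness
system in $G$, at most $8h^22^{-h/2}MQ$ pairs $(t,q)$ are cheap.
\end{lemma}
\begin{proof}
Let $\rho=\lfloor h/(16\log d)\rfloor$. An \emph{event} is a triple $(t,y,y')$,
with $y$ and $y'$ on different levels, such that some node reaches both a member of
$K_t(y)$ and a member of $K_t(y')$ by paths of length at most $\rho$.

We first show that every cheap pair $(t,q)$ has an event
$(t,y_j(q),y_{j'}(q))$. Take its search forest. For each of $h/32$ levels $j$,
choose a witness of $y_j(q)$ in the forest, and let $A_j$ consist of this witness and
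its ancestors within distance $\rho$. Suppose that the sets $A_j$ are pairwise
disjoint. At most $d$ of them contain a root, and each of the others has $\rho+1$
nodes. The forest then has at least
\[
\Bigl(\frac h{32}-d\Bigr)(\rho+1)>\frac h{64}\cdot\frac h{16\log d}=\varepsilon h^2
\]
nodes, a contradiction. So two of the chosen witnesses lie within distance $\rho$ of
their lowest common ancestor, which gives the event.

Now fix levels $j\ne j'$, and charge each event on these levels to a node $z$ that
reaches its two witnesses. At most $2d^\rho\le2\cdot2^{h/16}$ nodes are reachable
from $z$ within $\rho$ edges, so there are at most $4\cdot2^{h/8}$ choices for the
two witnesses. By (W2), the first witness leaves at most $2^{j+1}$ choices for $t$.
By (W1), there are then at most $2^{h/4}$ choices for $(y,y')$. The number of events
on these levels is therefore at most
\[
2^{h/8}M\cdot4\cdot2^{h/8}\cdot2^{j+1}\cdot2^{h/4}=8M2^{j+h/2}.
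\]
By~\eqref{eq:uniform}, each of them belongs to $Q2^{-j-j'}\le Q2^{-j-h}$ pairs
$(t,q)$. Summing over the fewer than $h^2$ choices of $(j,j')$ proves the lemma.
\end{proof}

\subsection{Write-Once Lower Bound}

\begin{proof}[Proof of Theorem~\ref{thm:symbolic}]
By~\eqref{eq:length}, we may assume that the running time satisfies $T\le h^2M$.
The final heap then has $O(T)\le2^{h/8}M$ nodes. Let every write use a fresh symbol,
and let $K_t(y)$ consist of the atom that $y$ holds after the update of round $t$.
An atom is written into one cell only, and by~\eqref{eq:renewal} it stays in a cell
of level $j$ for at most $2^j$ rounds. So (W1) and (W2) hold.

We choose the queries one at a time. Let $G_t$ be the heap just before the first
command of the query in round $t$ is read. If possible, choose $q_t$ such that
$(t,q_t)$ is not cheap in $G_t$, and otherwise choose it arbitrarily. In the second
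case, all $Q$ pairs of this round are cheap in the final heap, since that heap
contains $G_t$. By Lemma~\ref{lem:charging}, this happens in at most
$8h^22^{-h/2}M\le M/2$ rounds.

In every other round, the machine emits a witness of $y_j(q_t)$ for every level $j$,
and so it touches these witnesses while answering the query. By
Lemma~\ref{lem:forest}, this takes more than $\varepsilon h^2/d$ steps. Hence
$T\ge\varepsilon h^2M/(2d)=\Omega(n\log n)$.
\end{proof}

\section{Construction with Binary Data}
\label{sec:binary}

We keep the setup and the rounds, but now all written data are uniformly random bits
and all queries are uniformly random, with every choice independent. Put
\[
g=4\lceil\log h\rceil,\qquad
\ell=\Bigl\lfloor\frac h{32g}\Bigr\rfloor,\qquad
D=2^{g\ell}\le2^{h/32}.
\]
Throughout this section we assume, for a contradiction, that a pure machine solves
the binary pointer problem with running time
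\begin{equation}\label{eq:assumption}
T\le\frac{h^2M}{512\,d\,g^2}.
\end{equation}

Let $\mathcal C_t$ be the configuration just before the first command of the query
in round $t$ is read, and let $G_t$ be its heap. For every query $q$, let $P_t(q)$ be
the set of nodes of $G_t$ that the machine would touch in answering $q$ from
$\mathcal C_t$.

A round of the run begins with the read step for its first command. A node
\emph{changes} when it is allocated and when its slot is filled. Its \emph{age} in
$\mathcal C_t$ is $t-s+1$ if its latest change was in round $s$, and is infinite if
it has not changed since the setup. The \emph{window} of level $j$ is
\[
W_{t,j}=\{u\in G_t:\ 2^{j-g}<\operatorname{age}(u)\le2^j\}.
\]
For fixed $t$, each node lies in at most $g$ windows. Level $j$ is \emph{light} for
$(t,q)$ if $|P_t(q)\cap W_{t,j}|\le\ell$.

\subsection{Choosing the Witnesses}

Fix $t$ and $j$, and process the cells of level $j$ in lexicographic order. At each
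point, let $Z$ be the set of nodes that are already witnesses of $2^{h/8}$ of these
cells. For the next cell $y$, consider the sets
\begin{equation}\label{eq:family}
(P_t(q)\cap W_{t,j})\setminus Z,
\qquad\text{where $y_j(q)=y$ and $j$ is light for $(t,q)$.}
\end{equation}
If one of them is empty, or if $D$ of them are pairwise disjoint, call $y$
\emph{spread} and put $K_t(y)=\emptyset$. Otherwise, let $K_t(y)$ be the union of a
maximal pairwise disjoint subfamily, chosen by a fixed rule. Write $Z_{t,j}$ for the
final set $Z$. All these objects are determined by the input that precedes $q_t$.

\begin{lemma}\label{lem:witnesses}
For every input, the sets $K_t(y)$ form a witness system in the final heap, and
$|Z_{t,j}|\le2^{j-g}$. If $j$ is light for $(t,q)$ and $y_j(q)$ is not spread in
round $t$, then $P_t(q)$ meets $K_t(y_j(q))$.
\end{lemma}
\begin{proof}
A node in $Z$ is not chosen again, which gives (W1). A witness on level $j$ has age
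at most $2^j$, and every node changes at most twice, which gives (W2). Each set
$K_t(y)$ has at most $D\ell$ nodes, so
$|Z_{t,j}|\le2^jD\ell\,2^{-h/8}\le2^{j-g}$. For a cell that is not spread, the
sets~\eqref{eq:family} are nonempty, and by maximality each of them meets $K_t(y)$.
\end{proof}

\subsection{Counting the Spread Cells}

The bit in a spread cell can usually be recovered from a small sample of the window.
This limits the number of such cells. The next lemma is the only place where purity
is used.

\begin{lemma}\label{lem:spread}
Let $s_{t,j}$ be the number of spread cells of level $j$ in round $t$. For every
level $j$,
\[
\frac1M\sum_{t=1}^M\mathbb E[s_{t,j}]=O(2^j/h).
\]
\end{lemma}
\begin{proof}
Fix $t$, and let $x$ be the string of $2^j$ bits held by level $j$ after the update of
round $t$. Condition on all other random choices that precede $q_t$.
By~\eqref{eq:renewal}, the configuration $\mathcal B$ at the beginning of round
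$t-2^j+1$ does not depend on $x$. We describe a prefix-free code for $x$, for a decoder
that knows $\mathcal B$.

Let $Y_{t,j}$ be the set of nodes of age at most $2^{j-g}$ in $\mathcal C_t$, and let
$u_0$ be the last input node of $\mathcal B$. For a set $S\subseteq W_{t,j}$ chosen
below, put
\[
C=Y_{t,j}\cup Z_{t,j}\cup S\cup\{u_0\}.
\]
Number the nodes in order of allocation. The first part of the message gives the state,
the registers, and the number of nodes of $\mathcal C_t$, followed by $|C|$ and by the
number and contents of every node in $C$. There are $O(T)$ nodes, so this takes at most
$w(|C|+1)$ bits for some $w=O(h)$.

The decoder forms a partial configuration. Nodes in $C$ receive the transmitted
contents, the other nodes of $\mathcal B$ keep their contents from $\mathcal B$, and all
remaining nodes are undefined. A node of $\mathcal B$ can have changed only by having its
slot filled, and $u_0$ is the only input node of $\mathcal B$ for which this is possible.
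Thus, wherever it is defined, the partial configuration agrees with a configuration
obtained from $\mathcal C_t$ by emptying slots of non-input nodes.

The decoder runs each query separately from this partial configuration. It stops a run
after the last answer, after $T$ steps, at a read beyond the query, or when a register
holds an undefined node. By purity, every answer it obtains is correct, so it recovers
some of the bits of $x$. The second part of the message lists the other bits in order.
Its length is determined by the first part, so the code is prefix-free.

Suppose that $P_t(q)\cap W_{t,j}\subseteq Z_{t,j}\cup S$. Then every node of $P_t(q)$
either belongs to $C$, or has age greater than $2^j$ and is unchanged since $\mathcal B$.
The decoder's run on $q$ is therefore the true run, and it recovers the bit in $y_j(q)$.

Now put each node of $W_{t,j}$ into $S$ independently with probability $2^{-g}$, and
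consider a spread cell. If one of its sets~\eqref{eq:family} is empty, its bit is always
recovered. Otherwise it has $D$ disjoint such sets, each contained in $S$ with probability
at least $2^{-g\ell}=1/D$. Its bit is then recovered with probability at least
$1-(1-1/D)^D\ge1/2$. Hence, for every $x$, some choice of $S$ gives a message of length
at most
\[
w\bigl(|Y_{t,j}|+|Z_{t,j}|+2^{-g}|W_{t,j}|+2\bigr)+2^j-\frac{s_{t,j}}2 .
\]
The encoder uses that choice. A prefix-free code for $2^j$ uniform bits has expected
length at least $2^j$. Removing the conditioning, we obtain
\[
\mathbb E[s_{t,j}]\le
2w\,\mathbb E\bigl[|Y_{t,j}|+|Z_{t,j}|+2^{-g}|W_{t,j}|+2\bigr].
\]

A run has at most $dT$ changes, and each change gives a node age at most $a$ in at most
$a$ rounds. Therefore $\sum_t|Y_{t,j}|\le2^{j-g}dT$ and $\sum_t|W_{t,j}|\le2^jdT$. We also
have $|Z_{t,j}|\le2^{j-g}$ and $T\le h^2M$. So the average of $\mathbb E[s_{t,j}]$ over $t$
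is $O(h^32^{j-g})$, and the lemma follows from $2^g\ge h^4$.
\end{proof}

\subsection{Proof of the Binary Lower Bound}

\begin{proof}[Proof of Theorem~\ref{thm:binary}]
Assume~\eqref{eq:assumption}. Choose a random input and, independently, a uniform round
$t\in[1,M]$. We consider three conditions.
\begin{enumerate}[label=(\roman*),itemsep=2pt]
\item \emph{The query $q_t$ is answered in at most $4T/M$ steps.} By Markov's inequality,
this has probability at least $3/4$.
\item \emph{At most $h/4$ of the cells $y_j(q_t)$ are spread.} Given the preceding input,
each $y_j(q_t)$ is uniform on its level. By Lemma~\ref{lem:spread}, the expected number of
spread cells among them is $O(1)$. So this has probability $1-O(1/h)$.
\item \emph{The pair $(t,q_t)$ is not cheap in $G_t$.} For every input,
Lemma~\ref{lem:charging} applied to the final heap bounds the fraction of pairs $(s,q)$
that are cheap in $G_s$. The query $q_t$ is independent of $G_t$ and $K_t$, so this has
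probability at least $1-8h^22^{-h/2}$.
\end{enumerate}
Some outcome satisfies all three conditions. By (i) and Lemma~\ref{lem:forest}, the set
$P_t(q_t)$ forms a search forest of size
\[
|P_t(q_t)|\le\frac{4dT}M\le\frac{h^2}{128g^2}\le\varepsilon h^2.
\]
Each node lies in at most $g$ windows, so the number of levels that are not light is at
most
\[
\frac{g\,|P_t(q_t)|}{\ell+1}\le\frac{h^2}{128g}\cdot\frac{32g}h=\frac h4.
\]
By (ii) and Lemma~\ref{lem:witnesses}, the forest meets $K_t(y_j(q_t))$ for at least $h/2$
levels. This contradicts (iii). Hence~\eqref{eq:assumption} is false, and
by~\eqref{eq:length},
\[
T=\Omega\Bigl(\frac{h^2M}{\log^2h}\Bigr)
=\Omega\Bigl(\frac{n\log n}{(\log\log n)^2}\Bigr).\qedhere
\]
\end{proof}

\section{Off-Line Computation}
\label{sec:offline}

We now define the decision problem of Theorem~\ref{thm:offline}. The input is a list of $n$
atoms. Let $h$ be the largest positive multiple of $32$ with $4h(k+2M)\le n$, where $k$ and
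$M$ are as before. If there is no such $h$, the answer is $0$. Otherwise~\eqref{eq:length}
holds, and atoms beyond the first $4h(k+2M)$ are ignored.

Each cell now holds four atoms. For every round $t\in[1-k,M]$, the input contains $4h$
\emph{update atoms}, which are written into the $h$ cells on the path of that round. For
$t\ge1$ it also contains four \emph{test atoms} per level. The queries are not part of the
input. View them as strings of $4h$ bits, and let $q_1$ be the zero string. After the update
of round $t$, compare the $i$th test atom of level $j$ with its \emph{partner}, the $i$th
atom in $y_j(q_t)$, for all $i\in[1,4]$ and $j\in J$. The outcomes form a string
$b_t\in\{0,1\}^{4h}$, with $1$ meaning equal, and we set
\[
q_{t+1}=q_t\oplus b_t .
\]
The answer is the parity of the total number of ones in $b_1,\ldots,b_M$.

\begin{proof}[Proof of Theorem~\ref{thm:offline}]
A mutable machine counts the input with a binary counter and builds the field, the tree, and
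the directory in $2^{4h}h^{O(1)}=O(n)$ steps. It then spends $O(h)$ steps per round, for a
total of $O(n)$.

For the lower bound, take a write-once machine with running time $T\le h^2M$. Say that two
atoms are \emph{compared} when both are in registers at the start of a step. An adversary
maintains a partition of the atoms into classes of equal symbols, initially all singletons,
and answers comparisons according to it. Its only change is to add a singleton test atom to
the class of an update atom, provided that the test atom has not been compared with any member
of that class. Earlier answers thus remain valid, and the run so far is always a run on the
input described by the current partition. Each class contains at most one update atom.

At any moment, let $K_t(y)$ be the union of the classes of the four update atoms that $y$
holds in round $t$. Every atom is a witness of at most one cell, and (W2) follows
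from~\eqref{eq:renewal}, so this is a witness system. Level $j$ is \emph{blocked} for $(t,q)$
if a test atom of round $t$ and level $j$ has been compared with a member of $K_t(y_j(q))$.
The pair $(t,q)$ is \emph{bad} if it has a blocked level or is cheap in the current heap. The
heap, the classes, and the set of comparisons only grow, so a bad pair stays bad.

We count the bad pairs at the end of the run. The heap has $O(n+T)\le2^{h/8}M$ nodes, so
Lemma~\ref{lem:charging} bounds the cheap pairs. At most $d^2T$ ordered pairs of atoms have
been compared. If the first atom of such a pair is a test atom, it determines $t$ and $j$, and
the second atom determines at most one cell. By~\eqref{eq:uniform}, this comparison blocks a
level for at most $Q2^{-h}$ pairs $(t,q)$. The number of bad pairs is therefore at most
\begin{equation}\label{eq:bad}
8h^22^{-h/2}MQ+d^2TQ2^{-h}\le9h^22^{-h/2}MQ.
\end{equation}

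The adversary works in phases, during which the partition is fixed. A phase has a pair $(t,q)$
such that $q_t=q$ for the current partition, and all test atoms of rounds $t,\ldots,M$ are
singletons. The first phase has $t=1$ and $q=q_1$. A phase ends with the first step after which
at least $h/32$ levels are blocked for $(t,q)$. A step blocks at most $d$ of these levels, so
fewer than $h/32+d$ are blocked at that point.

The machine cannot give its answer during a phase. Indeed, the current partition has
$b_t=\cdots=b_M=0$. Adding one test atom of an unblocked level of round $t$ to the class of its
partner changes one bit of $b_t$. It changes no other $b_s$, because the later test atoms remain
singletons. Both inputs are consistent with the run, and their answers differ. So every phase
ends.

At the end of a phase, each test atom of an unblocked level of round $t$ may be added to the
class of its partner. These choices are independent, because the partners lie in different
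classes. They give at least $Q2^{-h/8-4d}$ possible values $q'$ of $q_{t+1}$. Let $A$ be the set
of those values with $y_j(q')\ne y_j(q)$ on every level. By~\eqref{eq:uniform},
\[
|A|\ge Q2^{-h/8-4d}-hQ2^{-h}\ge Q2^{-h/4}.
\]
Let $t'\in(t,M]$ be smallest such that $(t',q')$ is not bad for some $q'\in A$. The adversary
makes the additions that give $q_{t+1}=q'$. The test atoms of the rounds strictly between $t$
and $t'$ remain singletons, so $q_{t'}=q'$. Call these rounds \emph{skipped}. The additions
affect only witnesses of the cells $y_j(q)$, so $(t',q')$ is still not bad, and it becomes the
pair of the next phase. If no such $t'$ exists, all rounds after $t$ are skipped and the
partition is final.

Every skipped round contains at least $Q2^{-h/4}$ bad pairs. By~\eqref{eq:bad}, at most
$9h^22^{-h/4}M$ rounds are skipped, so at least $M/2$ phases follow the first one. When such a
phase starts, its pair is not cheap and has no blocked level. Before it ends, the machine must
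therefore touch witnesses on at least $h/32$ levels. By Lemma~\ref{lem:forest}, this takes more
than $\varepsilon h^2/d$ steps. Hence $T\ge\varepsilon h^2M/(2d)=\Omega(n\log n)$.
\end{proof}

\end{document}
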